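\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[The Poisson law for commuting maps]{The Poisson law for commuting maps and the pair correlation of visits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
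We study the visits to small balls of the orbits of a smooth $\Z^k$-action on a $d$-dimensional manifold. For an ergodic absolutely continuous measure with a nonzero Lyapunov exponent, we prove that at almost every center the first two moments of the visits decide whether the Poisson law holds. It follows that the law holds when the correlation of two Lipschitz observables decays like $|n|^{-p}$ with $p>k(1+2/d)$. In particular it holds for all exponentially mixing actions with an absolutely continuous measure, with no hypothesis of multiple mixing or hyperbolicity. The method also applies to bipermutive cellular automata, including Ledrappier's example, where mixing of order three fails.
\end{abstract}

\maketitle

\section{Introduction}

Consider a large number $J$ of events, each of probability $t/J$, and let $S$ count those which occur. Two facts are classical:

\begin{enumerate}
\item if the events are pairwise independent, then $S$ has mean $t$ and variance at most $t$;
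\item if they are jointly independent, then $S$ is close in law to a Poisson variable.
\end{enumerate}

The first fact is enough for Borel--Cantelli lemmas and laws of large numbers. In general it is not enough for the second, as one sees by counting the zeros of a random affine function modulo a prime.

We consider events coming from $k$ commuting maps. Throughout, $M$ is a closed Riemannian manifold of dimension $d$, and $n\mapsto T^n$ is an action of $\Z^k$ by $C^{1+\beta}$ diffeomorphisms, $\beta>0$. The action preserves a probability measure $\mu=h\cdot\mathrm{vol}$, with $h\in L^1$. We use the maximum norm on $\R^k$. Let $y$ be a Lebesgue point of $h$ with $h(y)>0$, and put
\[
\pi_r=r^{-1}\exp_y^{-1},\qquad L=(h(y)r^d)^{-1/k}.
\]
The times and places at which the orbit of $x$ comes near $y$ are recorded by
\begin{equation}\label{process}
N_r(x)=\sum_n\delta_{(n/L,\ \pi_r(T^nx))},
\end{equation}
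where the sum is over the $n\in\Z^k$ for which $T^nx$ is within the injectivity radius of $y$. When $x$ has law $\mu$, this is a point process on $\R^k\times T_yM$. We say that the \emph{Poisson law holds at $y$} if, as $r\to0$, it converges in law\footnote{We use the vague topology. Convergence means that $N_r(f)=\int f\,dN_r$ converges in law for each continuous $f$ with compact support; see \cite{Ka}. For $k=1$ these processes are studied in \cite{PS}.} to the Poisson process whose intensity is Lebesgue measure. In that case the hitting time
\[
\tau_r(x)=\min\{|n|:T^nx\in B(y,r)\}
\]
has an exponential limit law:
\begin{equation}\label{explaw}
\lim_{r\to0}\mu\big\{x:\ \mu(B(y,r))\,(2\tau_r(x))^k>s\big\}=e^{-s}\qquad(s>0).
\end{equation}

For one map the Poisson law has been derived from Young towers, from mixing combined with geometric assumptions, and from exponential mixing of all orders (see e.g.\ \cite{CC}, \cite{HY}, \cite{DFL}, \cite{AL}). Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKR} proved that exponential mixing of two observables makes a smooth measure Bernoulli. They asked whether it gives exponential mixing of all orders, and pointed out that the central limit theorem and the Poisson law would follow. For one map, Castro has since obtained the central limit theorem for SRB measures directly; \cite{MO} describes this work and the present state of the question.

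For $k\ge2$ the passage through multiple mixing is much harder. Mixing implies mixing of all orders for one transformation \cite{OA}, but not for $\Z^2$-actions \cite{Le}. Even for commuting toral automorphisms the implication rests on the $S$-unit theorem \cite{SW}; for rates see \cite{GS} and \cite{BV}. Poisson laws in higher rank have been proved on homogeneous spaces, by Dolgopyat and Fayad \cite{DF} and by Bj\"orklund and Gorodnik \cite{BG}. We know of no such result for a general smooth action of rank $k\ge2$, even an exponentially mixing one.

There is a geometric obstacle as well. The unstable manifolds of one element $T^a$ are in general contracted only by a cone in $\Z^k$, so conditioning on them fixes only a part of the earlier visits. Coarse Lyapunov manifolds are contracted by a whole half-space, but they need not equidistribute, and their foliation need not even be ergodic.

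Here we show that pair correlations are nevertheless sufficient. In Section~\ref{sec2} we prove, with no mixing assumption, that a limit of the processes \eqref{process} is Poisson as soon as its mean and variance are right (Theorem~\ref{main}). The idea is to slide the target along a coarse Lyapunov direction. This does not change its correlation with the visits in a half-space. After averaging over many translates the number of visits obeys a law of large numbers, which takes the place of equidistribution. In Section~\ref{sec3} we obtain the required moments from a polynomial rate of mixing (Theorem~\ref{poly}), and conclude that exponential mixing alone implies the Poisson law in every rank (Corollary~\ref{expo}). Section~\ref{sec4} treats a family of symbolic $\Z^2$-actions containing Ledrappier's.

The device of ordering the group by one weight and conditioning along expanding leaves is used in \cite{DF}, where the leaves do equidistribute. That positive entropy constrains the statistics of visits was found by Downarowicz and Lacroix \cite{DL}. Our statements allow $k=1$, but their purpose is the case $k\geq2$. We do not obtain the central limit theorem in higher rank, and the results on manifolds do not cover singular measures.

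\section{Pair correlation implies the Poisson law}\label{sec2}

We begin with a criterion for abstract point processes. Then we check that the limits of \eqref{process} satisfy it.

Let $V$ be a Euclidean space, possibly $\{0\}$, and write $(t,v)$ for the points of $\R^k\times V$. A \emph{test function} is a nonnegative Lipschitz function on this space with compact support. We write $\int f$ for the Lebesgue integral.

\begin{definition}
A point process $N$ on $\R^k\times V$ has \emph{Poisson moments} if for every test function $f$
\begin{equation}\label{moments}
\E N(f)=\int f,\qquad \Var N(f)\le\int f^2 .
\end{equation}
\end{definition}

Fix a nonzero linear functional $\lambda$ on $\R^k$. We write $f\prec u$ if the maximum of $\lambda(t)$ on $\supp f$ is strictly smaller than its minimum on $\supp u$. For $e\in V$ we put $u_e(t,v)=u(t,v-e)$. Part (i) of the next statement is a variant of Watanabe's characterization of the Poisson process \cite{Wa}.

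\begin{proposition}\label{crit}
Let $N$ have Poisson moments. Suppose that one of the following holds.

{\rm(i)} For all test functions $f\prec u$,
\[
\E\big[e^{-N(f)}N(u)\big]=\E\big[e^{-N(f)}\big]\int u.
\]

{\rm(ii)} There is a nonzero subspace $E\subset V$ such that, for all test functions $f\prec u$ and all $e\in E$,
\[
\E\big[e^{-N(f)}N(u)\big]=\E\big[e^{-N(f)}N(u_e)\big].
\]

Then $N$ is the Poisson process with Lebesgue intensity.
\end{proposition}

\begin{proof}
First we show that (ii) implies (i). Choose $K$ vectors $e\in E$ so far apart that the functions $u_e$ have disjoint supports, and let $\bar u$ be the average of these functions. Then $\int\bar u=\int u$ and $\int\bar u^2=K^{-1}\int u^2$. By (ii) and \eqref{moments},
\[
\Big|\E\Big[e^{-N(f)}\Big(N(u)-\int u\Big)\Big]\Big|
=\Big|\E\Big[e^{-N(f)}\Big(N(\bar u)-\int\bar u\Big)\Big]\Big|
\le\Big(\frac1K\int u^2\Big)^{1/2}.
\]
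Letting $K\to\infty$ gives (i).

Now assume (i). The intensity of $N$ is Lebesgue measure, so $\E|N(f)-N(f')|\le\int|f-f'|$. By approximation in $L^1$ and Fatou's lemma, \eqref{moments} extends to bounded measurable $f\ge0$ with compact support. Since hyperplanes are null, (i) extends in the same way to such functions $f$ and $u$ carried by $\{\lambda(t)<s\}$ and $\{\lambda(t)\ge s\}$ respectively.

Let $f$ be a test function, $u=1-e^{-f}$ and $\delta>0$. For $j\in\Z$ put
\[
u_j=u\,1_{\{j\delta\le\lambda(t)<(j+1)\delta\}},\qquad m_j=\int u_j,\qquad
F_j=\exp\big(-N(f\,1_{\{\lambda(t)<j\delta\}})\big).
\]
The quotient $F_{j+1}/F_j$ is the product of $1-u_j$ over the points of $N$. Hence
\[
0\le \frac{F_{j+1}}{F_j}-1+N(u_j)\le\frac12\big(N(u_j)^2-N(u_j^2)\big).
\]
By \eqref{moments} the right side has expectation at most $m_j^2/2$. We multiply by $F_j\le1$ and use (i) to get
\[
\big|\E F_{j+1}-e^{-m_j}\E F_j\big|\le m_j^2 .
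\]
Only finitely many $m_j$ are nonzero, and $\max_jm_j\le C(f)\delta$. Iterating,
\[
\Big|\E e^{-N(f)}-\exp\Big(-\int(1-e^{-f})\Big)\Big|\le\sum_jm_j^2\le C(f)\,\delta\int u.
\]
As $\delta$ is arbitrary, $N$ has the Laplace functional of the Poisson process.
\end{proof}

We return to the action $T$ and assume that it is ergodic. Its Lyapunov exponents are linear functionals on $\R^k$. We assume that one of them is nonzero; equivalently, some $T^a$ has positive entropy. The exponents which are positive multiples of this one form a \emph{coarse class}. Let $m\ge1$ be their total multiplicity, and let $\lambda$ be the member of the class such that all the members have the form $s\lambda$ with $s\ge1$. The geometric input we need is contained in the work of Brown, Rodriguez Hertz and Wang \cite{BRW}.

\begin{fact}\label{coarse}
There is a measurable partition of $M$ whose conditional measures $\mu_x$ have the following properties for $\mu$-almost every $x$.

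{\rm(a)} The measure $\mu_x$ is carried by a compact subset of an injectively immersed $C^1$ manifold $W(x)$ of dimension $m$, and is absolutely continuous with respect to the volume of $W(x)$.

{\rm(b)} For every $a\in\Z^k$ with $\lambda(a)<0$,
\[
\limsup_{j\to\infty}\frac1j\log\diam T^{ja}(\supp\mu_x)\le\lambda(a).
\]
\end{fact}

Here $W$ is the coarse Lyapunov foliation of \cite[\S4.3]{BRW}, and the partition is subordinate to it, with relatively compact atoms. The leaf $W(x)$ lies in the strong stable manifold of $T^a$ which corresponds to the exponents not exceeding $\lambda(a)$; see \cite[Proposition 4.5]{BRW}. This gives (b).

For (a), take $a$ with $\lambda(a)>0$. The entropy of $T^a$ is the sum of its entropies along the expanded coarse foliations \cite[Corollary 13.2]{BRW}. Each term is at most the corresponding sum of exponents, and equality implies absolute continuity of the conditional measures \cite[Theorem 7.2]{BRW}. Since $\mu$ is absolutely continuous, Pesin's formula \cite{Ma} forces equality in every term.

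We first pass from rays to cones. Fix $\Gamma\ge1$ such that, for all $n$, we have $|\lambda(n)|\le\Gamma|n|$ and $T^n$ is $e^{\Gamma|n|}$-Lipschitz.

\begin{lemma}\label{cone}
Let $\theta>0$. For almost every $x$, the inequality
\begin{equation}\label{contr}
\diam T^n(\supp\mu_x)\le e^{-\theta|n|/2}
\end{equation}
holds for all but finitely many $n$ with $\lambda(n)\le-\theta|n|$.
\end{lemma}

\begin{proof}
Fix an integer $Q\ge2(\Gamma+1)/\theta$. Given $n$ in the cone with $|n|\ge Q$, put $j=\lfloor|n|/Q\rfloor$ and write $n=ja+b$ with $a,b\in\Z^k$ and $|b|\le j/2$. Then $|a|\le2Q+1$, so only finitely many $a$ occur. Moreover
\[
j\lambda(a)\le-\theta|n|+\Gamma j/2<0.
\]
By Fact~\ref{coarse}(b), when $|n|$ is large the diameter in \eqref{contr} is at most
\[
e^{\Gamma j/2}\,e^{j\lambda(a)+j}\le e^{-\theta|n|+(\Gamma+1)j}\le e^{-\theta|n|/2}.\qedhere
\]
\end{proof}

The next proposition says that the target can be moved. From now on $V=T_yM$.

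\begin{proposition}\label{slide}
For $\mu$-almost every $y$ there is an $m$-dimensional subspace $E(y)\subset T_yM$ such that, for all test functions $f\prec u$ and all $e\in E(y)$,
\[
\lim_{r\to0}\int e^{-N_r(f)}\big(N_r(u)-N_r(u_e)\big)\,d\mu=0 .
\]
\end{proposition}

\begin{proof}
Let $E(x)=T_xW(x)$ and let $\mathcal H^m$ denote $m$-dimensional Hausdorff measure. By Fact~\ref{coarse}(a) and Lebesgue differentiation on the leaves, for almost every $x$ there is $c(x)\in(0,\infty)$ such that
\begin{equation}\label{flat}
r^{-m}\,(r^{-1}\exp_x^{-1})_*\mu_x\longrightarrow c(x)\,\mathcal H^m|_{E(x)}
\end{equation}
vaguely as $r\to0$. The theorems of Egorov and Lusin give a compact set $\Lambda$, of measure as close to $1$ as we wish, with these properties:
\begin{itemize}
\item $c$ and $E$ are continuous on $\Lambda$, and \eqref{flat} is uniform on $\Lambda$;
\item for each $\theta\in\{1,\frac12,\frac13,\dots\}$, the finite exceptional set in Lemma~\ref{cone} can be taken independent of $x\in\Lambda$.
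\end{itemize}
It suffices to treat the Lebesgue points $y\in\Lambda$ of $h$ for which $h(y)>0$ and $\mu(B(y,r)\setminus\Lambda)=o(r^d)$.

Fix such a $y$, together with $f$, $u$ and $e$. Choose $R$ so that $f$, $u$ and $u_e$ are supported in $\{|t|\le R,\ |v|<R\}$. Put
\[
B=B(y,Rr),\qquad B'=B(y,2Rr),\qquad w=u-u_e,\qquad w_n(z)=w(n/L,\pi_rz),
\]
with $w_n=0$ outside $B$. Below, $o(\cdot)$ refers to $r\to0$ and is uniform in $n$.

We first estimate the integral of $w_n$ along leaves. Suppose that $r_i\to0$, that $x_i\in\Lambda\cap B(y,Rr_i)$ and that $\pi_{r_i}x_i\to v$. Identify $T_{x_i}M$ with $T_yM$ by parallel transport. The maps $v'\mapsto\pi_{r_i}\exp_{x_i}(r_iv')$ converge locally uniformly to the translation by $v$. By the choice of $\Lambda$,
\[
r_i^{-m}(\pi_{r_i})_*\mu_{x_i}\longrightarrow c(y)\,\mathcal H^m|_{v+E(y)} .
\]
Since $e\in E(y)$, each function $w(t,\cdot)$ has integral zero over each plane $v+E(y)$. These functions form a compact family for the uniform norm. Therefore $\int w_n\,d\mu_x=o(r^m)$, uniformly in $x\in\Lambda\cap B$. For the same $x$, the ratio $\mu_x(B')/r^m$ is bounded away from zero. Thus
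\begin{equation}\label{cancel}
\Big|\int w_n\,d\mu_x\Big|\le o(1)\,\mu_x(B')\qquad(x\in\Lambda\cap B).
\end{equation}

Next we show that the earlier visits are almost constant along leaves. Fix $n$ with $w_n\not\equiv0$ and define $G_n$ by $G_n(T^nx)=e^{-N_r(x)(f)}$, that is,
\[
G_n(z)=\exp\Big(-\sum_{n'}f\big(n'/L,\pi_rT^{n'-n}z\big)\Big).
\]
Only $O(L^k)$ indices $n'$ contribute. Since $f\prec u$, there is $\delta>0$, independent of $n$ and $r$, such that all of them satisfy
\[
\lambda(n'-n)\le-\delta L,\qquad \delta L/\Gamma\le|n'-n|\le2RL .
\]
So $n'-n$ lies in the cone of Lemma~\ref{cone} for a fixed $\theta\le\delta/(2R)$. The functions $f(t,\pi_r(\cdot))$ have Lipschitz constant $O(1/r)$. Hence, for $x\in\Lambda$, the oscillation of $G_n$ on $\supp\mu_x$ is at most
\begin{equation}\label{osc}
O\big(L^kr^{-1}e^{-\theta\delta L/(2\Gamma)}\big)=o(1).
\end{equation}

We claim that for almost every $x$
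\[
\Big|\int G_nw_n\,d\mu_x\Big|\le o(1)\,\mu_x(B')+\|w\|_\infty\,\mu_x(B\setminus\Lambda).
\]
If $\mu_x(\Lambda\cap B)=0$, this follows from $0\le G_n\le1$. Otherwise $\mu_x=\mu_{x'}$ for some $x'\in\Lambda\cap B$, and it follows from \eqref{cancel} and \eqref{osc}. Integrating in $x$ gives
\[
\Big|\int G_nw_n\,d\mu\Big|\le o(1)\,\mu(B')+\|w\|_\infty\,\mu(B\setminus\Lambda)=o(r^d).
\]
By invariance of $\mu$, the integral in the statement equals $\sum_n\int G_nw_n\,d\mu$. This sum has $O(L^k)=O(r^{-d})$ nonzero terms, so it tends to zero.
\end{proof}

Since $y$ is a Lebesgue point and $L^kh(y)r^d=1$, a Riemann sum argument gives
\begin{equation}\label{mean}
\lim_{r\to0}\E N_r(f)=\int f
\end{equation}
for each continuous $f$ with compact support. In particular the processes $N_r$ are tight. By a \emph{limit process at $y$} we mean a limit in law of $N_{r_i}$ along some sequence $r_i\to0$.

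\begin{theorem}\label{main}
Let $T$ be a $C^{1+\beta}$ action of $\Z^k$ on a closed manifold, with an ergodic absolutely continuous invariant probability $\mu$ and a nonzero Lyapunov exponent. For $\mu$-almost every $y$, every limit process at $y$ which has Poisson moments is a Poisson process. Hence the Poisson law holds at $y$ if and only if all the limit processes at $y$ have Poisson moments.
\end{theorem}

\begin{proof}
Take $y$ as in Proposition~\ref{slide}, and suppose that $N_{r_i}$ converges to a process $N$ with Poisson moments. For a test function $u$, the nonnegative variables $N_{r_i}(u)$ converge in law to $N(u)$. By \eqref{mean} and \eqref{moments} their means converge to the mean of $N(u)$, so they are uniformly integrable. The same holds for $u_e$. We can therefore pass to the limit in Proposition~\ref{slide} and obtain condition (ii) of Proposition~\ref{crit}. Thus $N$ is Poisson. The last assertion follows from tightness, since the Poisson process satisfies \eqref{moments}.
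\end{proof}

\begin{remark}
The condition on the moments cannot be omitted. Let $A$ be a hyperbolic automorphism of the two-torus and let $T^{(i,j)}=A^i\times A^j$. The set of times at which an orbit visits a product of two balls is then itself a product set, and the Poisson law fails.

The proof uses no ergodic property of the foliation $W$, and mixing would not provide one. Indeed, take the product of two exponentially mixing actions such that no exponent of the first is proportional to an exponent of the second. The product is exponentially mixing, but each coarse leaf stays inside a copy of one factor.
\end{remark}

\section{Decay of correlations and hitting times}\label{sec3}

We now check the moment condition of Theorem~\ref{main}. Put $\|\varphi\|=\sup|\varphi|+\Lip(\varphi)$.

\begin{definition}
The action is \emph{mixing with exponent $p$} if there is $C$ such that, for all Lipschitz $\varphi,\psi$ and all $n\neq0$,
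\[
\big|\Cov_\mu(\varphi,\psi\circ T^n)\big|\le C|n|^{-p}\|\varphi\|\,\|\psi\| .
\]
It is \emph{exponentially mixing} if this holds with $e^{-\eta|n|}$ in place of $|n|^{-p}$, for some $\eta>0$.
\end{definition}

In this section we assume mixing with exponent $p>k(1+2/d)$. We can then fix numbers $\kappa,\kappa'$ with
\[
\frac kd<\kappa<\kappa'<\frac{p-k}2 .
\]
For $0<\rho\le1$ let $Z_\rho$ be a maximal $\rho$-separated subset of $M$. Let $\mathcal G(z,\rho)$ be the set of functions $g$ which vanish outside $B(z,3\rho)$ and satisfy $|g|\le1$ and $\Lip(g)\le1/\rho$. Put
\[
c_n(z,\rho)=\sup\big\{|\Cov_\mu(g,g'\circ T^n)|:\ g,g'\in\mathcal G(z,\rho)\big\}.
\]
The sum of these numbers over all centers has the same bound as a single one.

\begin{lemma}\label{signs}
For $n\ne0$ we have $\sum_{z\in Z_\rho}c_n(z,\rho)\le C\rho^{-2}|n|^{-p}$.
\end{lemma}

\begin{proof}
By volume comparison, $Z_\rho$ is the union of a bounded number of $7\rho$-separated sets. It suffices to sum over one of them. For each of its points $z$ choose $g_z,g_z'\in\mathcal G(z,\rho)$ with $\Cov_\mu(g_z,g'_z\circ T^n)\ge c_n(z,\rho)/2$. Let $\varepsilon_z$ be independent uniform random signs, and put
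\[
\varphi=\sum_z\varepsilon_zg_z,\qquad\psi=\sum_z\varepsilon_zg'_z .
\]
The balls $B(z,3\rho)$ are at mutual distance at least $\rho$, so $\|\varphi\|,\|\psi\|\le3/\rho$. The average of $\Cov_\mu(\varphi,\psi\circ T^n)$ over the signs is $\sum_z\Cov_\mu(g_z,g_z'\circ T^n)$. The mixing bound for $\varphi$ and $\psi$ gives the result.
\end{proof}

The next lemma deals separately with short and with long times. It follows the usual scheme of excluding early returns and bad centers by the Borel--Cantelli lemma (compare \cite{Sa} and \cite{CC}).

\begin{lemma}\label{centers}
{\rm(a)} The sets
\[
G_c=\{x:\ \dist(T^nx,x)\ge c|n|^{-\kappa}\text{ for all }n\ne0\},\qquad c>0,
\]
cover $\mu$-almost all of $M$.

{\rm(b)} There is $\gamma>0$ with the following property. For almost every $y$ and all sufficiently small $\rho=2^{-j}$, every $z\in Z_\rho$ with $\dist(z,y)<\rho$ satisfies
\begin{equation}\label{tail}
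\sum_{|n|\ge\rho^{-1/\kappa'}}c_n(z,\rho)\le\rho^{d+\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
(a) Let $X_H$ be the set of $x$ such that $\mu(B(x,s))\le Hs^d$ for all $s>0$. These sets cover almost all of $M$ as $H\to\infty$. Fix $H$ and $n\neq0$, and put $\rho=|n|^{-\kappa}$. For $z\in Z_\rho$ choose a nonnegative $g_z\in\mathcal G(z,\rho)$ equal to $1$ on $B(z,2\rho)$.

If $x\in X_H$ and $\dist(T^nx,x)<\rho$, take $z\in Z_\rho$ within distance $\rho$ of $x$. Then $g_z(x)g_z(T^nx)=1$ and $\int g_z\,d\mu\le H(4\rho)^d$. Also $\sum_z\int g_z\,d\mu\le C$, by bounded overlap. Summing over the $z$ which occur and using Lemma~\ref{signs},
\begin{align*}
\mu\{x\in X_H:\dist(T^nx,x)<\rho\}&\le\sum_z\Big(\Big(\int g_z\,d\mu\Big)^2+c_n(z,\rho)\Big)\\
&\le CH|n|^{-\kappa d}+C|n|^{2\kappa-p}.
\end{align*}
This is summable over $\Z^k\setminus\{0\}$, because $\kappa d>k$ and $p-2\kappa>k$. So almost every $x$ satisfies $\dist(T^nx,x)\ge|n|^{-\kappa}$ for all but finitely many $n$. Such an $x$ is not fixed by any $T^n$ with $n\neq0$, since it would be fixed by all its powers. Hence it lies in some $G_c$.

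(b) Define $\gamma>0$ by $2\gamma=(p-k)/\kappa'-2$. By Lemma~\ref{signs}, the sum over $z\in Z_\rho$ of the left side of \eqref{tail} is at most $C\rho^{2\gamma}$. So \eqref{tail} fails for at most $C\rho^{\gamma-d}$ points $z$. The balls of radius $\rho$ around these points have total volume at most $C\rho^\gamma$, which is summable along $\rho=2^{-j}$. The Borel--Cantelli lemma concludes the proof.
\end{proof}

\begin{theorem}\label{poly}
Let $T$ be a $C^{1+\beta}$ action of $\Z^k$ on a closed $d$-dimensional manifold, with an absolutely continuous invariant probability $\mu$ and a nonzero Lyapunov exponent. If the action is mixing with exponent $p>k(1+2/d)$, then the Poisson law holds at $\mu$-almost every point.
\end{theorem}

\begin{proof}
Almost every $y$ satisfies Theorem~\ref{main} and Lemma~\ref{centers}(b), and admits $c>0$ such that $\mu(B(y,r)\setminus G_c)=o(r^d)$. We show that every limit process at such a point has Poisson moments.

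Let $f$ be a test function supported in $\{|t|\le R,\ |v|<R\}$. Put $B=B(y,Rr)$ and $f_n(z)=f(n/L,\pi_rz)$, with $f_n=0$ outside $B$. We discard the visits which fall outside $G_c$, and consider
\[
S_r=\sum_n(f_n1_{G_c})\circ T^n .
\]
Then $0\le S_r\le N_r(f)$, and
\begin{equation}\label{discard}
\E\big(N_r(f)-S_r\big)\le CL^k\mu(B\setminus G_c)\longrightarrow0 .
\end{equation}

Choose $\rho=2^{-j}$ with $Rr\le\rho<2Rr$, and $z\in Z_\rho$ within distance $\rho$ of $y$. Put $D=\rho^{-1/\kappa'}$. If $x\in G_c\cap B$ and $0<|n|<D$, then for small $r$
\[
\dist(T^nx,x)\ge c\rho^{\kappa/\kappa'}>2\rho,
\]
so $T^nx\notin B$. Hence the pairs with $0<|n-n'|<D$ contribute nothing to $S_r^2$.

For the pairs with $|n-n'|\ge D$ we drop the factors $1_{G_c}$. After division by a constant depending only on $f$ and $R$, all the $f_n$ belong to $\mathcal G(z,\rho)$. Thus
\[
\int (f_n\circ T^n)(f_{n'}\circ T^{n'})\,d\mu\le\int f_n\,d\mu\int f_{n'}\,d\mu+Cc_{n'-n}(z,\rho).
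\]
There are $O(L^k)$ relevant values of $n$. Adding the diagonal terms and using \eqref{tail} and \eqref{mean}, we obtain
\[
\E S_r^2\le\E N_r(f^2)+\big(\E N_r(f)\big)^2+CL^k\rho^{d+\gamma}\longrightarrow\int f^2+\Big(\int f\Big)^2 .
\]

Now suppose that $N_{r_i}$ converges to $N$. By \eqref{discard}, $S_{r_i}$ converges in law to $N(f)$. The sequence is bounded in $L^2$, so $\E N(f)=\lim\E S_{r_i}=\int f$. Fatou's lemma then gives $\Var N(f)\le\int f^2$, and Theorem~\ref{main} applies.
\end{proof}

For exponential mixing the assumption on the exponents is automatic. By \cite[Proposition 1.3]{DKR}, a $C^{1+\beta}$ diffeomorphism which is exponentially mixing for a nonatomic measure has a positive Lyapunov exponent. Applying this to one generator, we obtain the following.

\begin{corollary}\label{expo}
Every $C^{1+\beta}$ action of $\Z^k$ on a closed manifold which is exponentially mixing for an absolutely continuous probability $\mu$ satisfies the Poisson law at $\mu$-almost every $y$. In particular \eqref{explaw} holds. Moreover, if $\omega_d$ is the volume of the unit ball of $\R^d$, then for every $s>0$
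\[
\lim_{J\to\infty}\mu\Big\{x:\ \omega_d\,h(y)\,(2J)^k\min_{|n|\le J}\dist(T^nx,y)^d>s\Big\}=e^{-s}.
\]
\end{corollary}

Both limits are probabilities that the Poisson process has no point in the product of a cube and a ball, of total volume $s$. They also hold under the hypotheses of Theorem~\ref{poly}.

\begin{remark}
The corollary applies to any action by automorphisms of a compact nilmanifold whose nonzero elements are all ergodic. The proof uses only the estimate for two observables in \cite{GS}, and none of the higher order estimates of \cite{GS} or \cite{BV}.
\end{remark}

\section{The Poisson law without multiple mixing}\label{sec4}

Proposition~\ref{crit} also applies to systems in which multiple mixing is false. Let $A$ be an alphabet with $q\ge2$ letters, and let $\phi:A^2\to A$ be bijective in each variable separately. It defines a bipermutive cellular automaton, whose space-time diagrams form the set
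\[
X=\big\{x\in A^{\Z^2}:\ x(i,j+1)=\phi\big(x(i,j),x(i+1,j)\big)\text{ for all }i,j\big\}.
\]
The automaton preserves the uniform Bernoulli measure. So there is a unique probability $\mu$ on $X$ under which every row has this law, and it is invariant under the shifts $T^n$, $n\in\Z^2$. Addition modulo $2$ gives Ledrappier's example \cite{Le}, which is not mixing of order three. We assume no algebraic structure on $\phi$.

The \emph{word at $n=(i,j)$} is $x(i,j)\cdots x(i+\ell-1,j)$. Given a sequence $y\in A^{\mathbb N}$, let $N_\ell$ be the point process on $\R^2$ formed by the points $q^{-\ell/2}n$ such that the word at $n$ equals the initial word of length $\ell$ of $y$.

\begin{theorem}
For almost every $y$, with respect to the uniform Bernoulli measure, $N_\ell$ converges in law as $\ell\to\infty$ to the Poisson process with Lebesgue intensity.
\end{theorem}

\begin{proof}
Put $\lambda(i,j)=i+j$. For $j_0\le j$, the letter $x(i,j)$ is a function of $x(i,j_0),\dots,x(i+j-j_0,j_0)$ which is bijective in the first variable and in the last. Taking $j_0$ very negative, we see that for $n=(i,j)$:
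\begin{enumerate}
\item $x(n)$ is uniform and independent of the family $\{x(n'):\lambda(n')<\lambda(n)\}$;
\item $x(n)$ is uniform and independent of the family $\{x(i',j'):i'>i\}$.
\end{enumerate}
By (1), the word at $n$ is uniform and independent of all the letters $x(n')$ with $\lambda(n')<\lambda(n)$. Hence $\E N_\ell(u)\to\int u$. Moreover, for test functions $f\prec u$ and large $\ell$,
\begin{equation}\label{exact}
\E\big[e^{-N_\ell(f)}N_\ell(u)\big]=\E\big[e^{-N_\ell(f)}\big]\,\E N_\ell(u).
\end{equation}

By (1) and (2), the words at two distinct sites are independent unless the difference of the sites lies in
\[
\Delta_\ell=\{(i,j)\ne0:\ |i|<\ell,\ |i+j|<\ell\}.
\]
Let $C_\ell\subset X$ be the event that the word at $0$ is the initial word of $y$, and put
\[
\eta_\ell(y)=q^\ell\sum_{n\in\Delta_\ell}\mu(C_\ell\cap T^{-n}C_\ell).
\]
Then for every test function $f$
\begin{equation}\label{second}
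\E N_\ell(f)^2\le\E N_\ell(f^2)+\big(\E N_\ell(f)\big)^2+C(f)\,\eta_\ell(y).
\end{equation}

The mean of $\eta_\ell$ over $y$ is the sum, over $n\in\Delta_\ell$, of the probability that the words at $0$ and at $n$ coincide. We claim that each of these probabilities is $q^{-\ell}$. Replacing $n=(i,j)$ by $-n$ if necessary, we may assume that $\lambda(n)>0$ or $i<0$. The two words coincide when $x(i+s,j)=x(s,0)$ for $0\le s<\ell$. In the first case we impose these equations in increasing order of $s$ and use (1). In the second we impose them in decreasing order and use (2). Each equation has conditional probability $1/q$, which proves the claim.

So the mean of $\eta_\ell$ is at most $4\ell^2q^{-\ell}$. This is summable, and $\eta_\ell(y)\to0$ for almost every $y$. For such $y$, \eqref{second} shows that the variables $N_\ell(f)$ are bounded in $L^2$ and that every limit process has Poisson moments. Passing to the limit in \eqref{exact} gives condition (i) of Proposition~\ref{crit}, with $V=\{0\}$. Hence every limit process is Poisson.
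\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} M. Auer and S. Liu, \emph{Trimmed strong laws and distributional limits for exponentially mixing systems}, arXiv:2601.08126.

\bibitem{BV} T. B\'enard and P. Varj\'u, \emph{Exponential multiple mixing for commuting automorphisms of a nilmanifold}, Ergodic Theory Dynam. Systems \textbf{44} (2024).

\bibitem{BG} M. Bj\"orklund and A. Gorodnik, \emph{Poisson approximation and Weibull asymptotics in the geometry of numbers}, Trans. Amer. Math. Soc. \textbf{376} (2023).

\bibitem{BRW} A. Brown, F. Rodriguez Hertz and Z. Wang, \emph{Smooth ergodic theory of $\Z^d$-actions}, J. Mod. Dyn. \textbf{19} (2023). Numbering as in arXiv:1610.09997.

\bibitem{CC} J.-R. Chazottes and P. Collet, \emph{Poisson approximation for the number of visits to balls in non-uniformly hyperbolic dynamical systems}, Ergodic Theory Dynam. Systems \textbf{33} (2013).

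\bibitem{DF} D. Dolgopyat and B. Fayad, \emph{Deviations of ergodic sums for toral translations II. Boxes}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{132} (2020).

\bibitem{DFL} D. Dolgopyat, B. Fayad and S. Liu, \emph{Multiple Borel--Cantelli lemma in dynamics and MultiLog law for recurrence}, J. Mod. Dyn. \textbf{18} (2022).

\bibitem{DKR} D. Dolgopyat, A. Kanigowski and F. Rodriguez Hertz, \emph{Exponential mixing implies Bernoulli}, Ann. of Math. \textbf{199} (2024). Numbering as in arXiv:2106.03147.

\bibitem{DL} T. Downarowicz and Y. Lacroix, \emph{The law of series}, Ergodic Theory Dynam. Systems \textbf{31} (2011).

\bibitem{GS} A. Gorodnik and R. Spatzier, \emph{Mixing properties of commuting nilmanifold automorphisms}, Acta Math. \textbf{215} (2015).

\bibitem{HY} N. Haydn and F. Yang, \emph{Poisson law for returns of maps on compact manifolds}, arXiv:1602.01923.

\bibitem{Ka} O. Kallenberg, \emph{Random Measures, Theory and Applications}, Springer, 2017.

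\bibitem{Le} F. Ledrappier, \emph{Un champ markovien peut \^etre d'entropie nulle et m\'elangeant}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{287} (1978).

\bibitem{MO} A. Maldonado and T. A. O'Hare, \emph{Exponentially mixing SRB measures with exponential Pesin tails are exponentially mixing of all orders}, arXiv:2612.36292.

\bibitem{Ma} R. Ma\~n\'e, \emph{A proof of Pesin's formula}, Ergodic Theory Dynam. Systems \textbf{1} (1981).

\bibitem{OA} OpenAI, \emph{Rokhlin's multiple-mixing problem for one transformation}, preprint, 2026.

\bibitem{PS} F. P\`ene and B. Saussol, \emph{Spatio-temporal Poisson processes for visits to small sets}, Israel J. Math. \textbf{240} (2020).

\bibitem{Sa} B. Saussol, \emph{Recurrence rate in rapidly mixing dynamical systems}, Discrete Contin. Dyn. Syst. \textbf{15} (2006).

\bibitem{SW} K. Schmidt and T. Ward, \emph{Mixing automorphisms of compact groups and a theorem of Schlickewei}, Invent. Math. \textbf{111} (1993).

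\bibitem{Wa} S. Watanabe, \emph{On discontinuous additive functionals and L\'evy measures of a Markov process}, Japan. J. Math. \textbf{34} (1964).

\end{thebibliography}

\end{document}
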